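# Simple auctions beat 1 − 1/e for submodular bidders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simultaneous first-price auctions guarantee a $1-1/e$ fraction of the optimal welfare at equilibrium when bidders are submodular. Roughgarden asked whether a simple auction can do better and, in particular, match the Feige–Vondrák approximation ratio. We answer yes. We construct a prior-free, one-shot auction with polynomial-length bids whose Bayes–Nash equilibria all achieve $1-1/e+10^{-4}$. For mixed Nash equilibria, a variant matches the integrality gap of the configuration LP. We also improve the bound on that gap to $0.6368$.

## 1. Introduction

There are $n\ge2$ bidders and a set $M$ of $m$ items. Valuations are monotone, with $v_i(\emptyset)=0$ and $v_i(M)\le1$. They are drawn independently from priors that the mechanism does not know. Utilities are quasilinear, and OPT denotes the expected optimal welfare.

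A *$\delta$-equilibrium* is a profile of independent mixed strategies from which no bidder can gain more than $\delta$ in ex-ante expected utility. This includes all Bayes–Nash equilibria and, under complete information, all mixed Nash equilibria. Put $\rho_0=1-1/e=0.63212\ldots$

### Previous results

Syrgkanis and Tardos [ST] proved that simultaneous first-price auctions achieve $\rho_0\,\mathrm{OPT}$ at every Bayes–Nash equilibrium for submodular, and even XOS, bidders. This is tight for submodular bidders, already under complete information [CKST]. To my knowledge, no better guarantee was known for any *simple* auction, meaning one with a sub-doubly-exponential number of actions [R1]. At approximate equilibria, no simple auction can beat $1-1/(2e)$ [DV, R1].

Ignoring incentives, Feige and Vondrák [FV] round the configuration LP with ratio $\rho_0+\epsilon_0$ for a small constant $\epsilon_0>0$, usually quoted as about $10^{-5}$. Roughgarden asks [R2, §7.5.4; also R3]: "can this better upper bound also be realized as the POA of a simple auction?" The known conversion of rounding algorithms into equilibrium guarantees [DKT] loses a constant factor, so it does not answer this.

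### New results

**Theorem 1 (Bayes–Nash equilibria).** Let $\rho_1=\rho_0+10^{-4}$. For all $n,m$ and $\varepsilon\in(0,1)$, there are a prior-free sealed-bid auction with bids of $\mathrm{poly}(n,m,\log(1/\varepsilon))$ bits and a number $\delta=(\varepsilon/nm)^{O(1)}$ with the following property. For all independent priors over submodular valuations, every $\delta$-equilibrium has expected welfare at least $\rho_1\mathrm{OPT}-\varepsilon$.

A *lottery* $D$ is a distribution over bundles. Write $v(D)=\mathbb E_{S\sim D}v(S)$ and $x_j(D)=\Pr_{S\sim D}[j\in S]$. A profile of lotteries is *feasible* if $\sum_i x_j(D_i)\le1$ for all $j$. The configuration LP value, $\mathrm{LP}\ge\mathrm{OPT}$, is the maximum of $\sum_i v_i(D_i)$ over feasible profiles.

An *oblivious $\rho$-rounding* for a valuation class maps each feasible profile to a random allocation $(T_i)$ such that $\mathbb E\,v(T_i)\ge\rho\,v(D_i)$ for every $i$ and every $v$ in the class.

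**Theorem 2 (lossless conversion).** Suppose a class has an oblivious $\rho$-rounding. Then there is an auction, with bid length and $\delta$ as in Theorem 1, whose complete-information $\delta$-equilibria all have welfare at least $\rho\,\mathrm{LP}-\varepsilon$.

**Theorem 3 (better rounding).** Submodular valuations have an oblivious $\rho_2$-rounding, where
$$\rho_2=1-\tfrac12\left(e^{-1}+e^{-3/2}+e^{-2}\right)=0.63682\ldots$$

For integer values bounded by $V$, rescale and take $\varepsilon=10^{-5}/V$. Theorems 2 and 3 then give a mixed price of anarchy below $1.5704$, compared with $e/(e-1)=1.5819\ldots$ Theorem 3 also improves the approximation ratio of [FV] with demand queries.

The auctions have finite action sets, so exact equilibria exist [MW]. Requesting nothing guarantees nonnegative utility. All payments are nonnegative, apart from bonuses totalling at most $\varepsilon$.

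### Approach

Our pricing resembles the uniform-price framework of Caragiannis, Fotakis and Skoulakis [CFS] for one divisible good. They charge everyone the dual price of the capacity constraint, which is a power of an aggregate of the bids. Equilibria then maximize a concave function, which approaches the true welfare as the distortion from each bidder's influence on the price vanishes.

We borrow the aim of removing that influence, and we price divisible *ex-ante* resources: the expected demand for each item, and the variance of that demand. Prices are again powers of aggregate demand. To remove a bidder's influence on her prices, we evaluate them at another bidder's forecast. Every equilibrium then nearly solves a concave relaxation of the welfare problem.

Bounding expected demand alone cannot beat $\rho_0$, even for one item. We show that optimal allocations also satisfy a variance bound (§2), and that this bound permits better rounding (§3).

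Pricing by other agents' messages goes back to Hurwicz [H]. Eliciting bidders' knowledge of one another appears in [ACM, CLL], and we use Brier's score [B] to do it. Sampling two bundles and recombining them "diagonally" is an idea of [FV].

### Notation

Order the items. For a submodular $v$ and $j\in S$, let $w_j(S)=v(S_{\le j})-v(S_{<j})$. Let $w_j(S)=0$ for $j\notin S$. Then
$$v(T)\ge\sum_{j\in T}w_j(S)\quad\text{for all }T,\quad\text{with equality for }T=S.\tag{1}$$

## 2. Optimal allocations have small variance

**Lemma 4.** Let $W\in[n]$ be a function of independent variables $v_1,\dots,v_n$, and let $x_i=\Pr[W=i\mid v_i]$. Then $\sum_i\operatorname{Var}x_i\le1/2$.

*Proof.* Give $i$ the score $\xi_i=x_i-\mathbb Ex_i$ and an independent uniform tie-breaker. Let $W^*$ be the index with the highest score. Let $h_i$ be the probability that $W^*=i$, given $v_i$ and $i$'s tie-breaker. Then
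$$\sum_i\operatorname{Var}x_i=\mathbb E\,\xi_W\le\mathbb E\,\xi_{W^*}=\sum_i\operatorname{Cov}(x_i,h_i).$$
By Cauchy–Schwarz, $\sum_i\operatorname{Var}x_i\le\sum_i\operatorname{Var}h_i$.

Take two independent profiles of scores and tie-breakers. Let $F$ be the event that the top entry of the first profile also beats every entry of the second that has a different index. Define $F'$ symmetrically. Each event has probability $\sum_i\mathbb Eh_i^2$.

If both events occur, the two top entries have the same index. Hence $2\sum_i\mathbb Eh_i^2\le1+\sum_i(\mathbb Eh_i)^2$, which implies $\sum_i\operatorname{Var}h_i\le1/2$. ∎

## 3. The pair rule

Each bidder $k$ submits two bundles $(S_k,S'_k)$. The rule first swaps each pair independently with probability $1/2$. After the swap, bidder $k$'s *letter* at item $j$ is

- $\mathsf A$ if $j\in S_k\setminus S_k'$,
- $\mathsf B$ if $j\in S_k'\setminus S_k$,
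- $\mathsf C$ if $j\in S_k\cap S'_k$.

Otherwise she has no letter at $j$. She is *flexible* at $j$ if her letter is $\mathsf A$ or $\mathsf B$. Let $\theta=1/125$ and $\eta=1/124$, so that $(1-\theta)\eta=\theta$.

**Mode I (probability $1-\theta$).** Draw independent uniform times $t_k\in[0,1]$. Call $k$ *late* if $t_k>1-\eta$. In order of time, each bidder takes what remains of $S_k$, or of $S_k\cup S_k'$ if she is late.

**Mode II (probability $\theta$).** Draw a uniformly random order $\prec$ of the bidders and set
$$J_i=M\setminus\Big(\bigcup_{k\prec i}S_k\cup\bigcup_{k\succ i}S'_k\Big).$$
Bidder $i$ is *eligible* for $j$ if her letter is $\mathsf A$ and $j\notin J_i$, or if her letter is $\mathsf B$ and $j\in J_i$.

Two groups compete for $j$: the eligible bidders and the $\mathsf C$-bidders. If both groups are nonempty, select the eligible group with probability $2/5$ and the other with probability $3/5$. If only one is nonempty, select it. A uniformly random member of the selected group gets $j$.

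For a random pair $(S_k,S_k')$, define its *usage* of item $j$ by
$$u_{kj}=\tfrac12\big(\Pr[j\in S_k]+\Pr[j\in S_k']\big),\qquad c_{kj}=\Pr[j\in S_k\cap S_k'].$$

**Lemma 5.** Let $q_{kj},\sigma_{kj}\ge0$ satisfy, for every $j$,
$$\sum_kq_{kj}\le1,\qquad\sum_k(\sigma_{kj}+2q_{kj})\le\tfrac52.\tag{2}$$
Put $y_{kj}=q_{kj}e^{-0.4q_{kj}}$. Suppose the bidders $k\ne i$ submit independent random pairs with
$$u_{kj}\le y_{kj},\qquad c_{kj}\le y_{kj}^2+\sigma_{kj}.\tag{3}$$
Bidder $i$ has a submodular valuation $v$ and draws $R,R'$ independently from a lottery $D$. In each set she independently keeps each item $j$ with probability $\tau e^{-0.4q_{ij}}$, where $\tau\in[0,1]$. She submits the resulting pair $(S,S')$. Then her expected value is at least $\tau\rho_1v(D)$.

*Proof.* Put $w_j=w_j(R)\mathbf 1[j\in S]$ and $w'_j=w_j(R')\mathbf 1[j\in S']$. By (1), $v$ dominates the additive functions $w$ and $w'$. The objects $(S,w)$ and $(S',w')$ are exchangeable, so we may ignore $i$'s own swap.

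When an item $j$ is fixed we drop its index and write
$$L=\sum_kq_k,\quad Y=\sum_{k\ne i}y_k^2,\quad P=\prod_{k\ne i}(1-u_k),\quad I=\int_0^1\prod_{k\ne i}(1-tu_k)\,dt.$$
Let $p_{\mathsf X}$ be the probability that $i$ wins $j$ in Mode II, given that her letter is $\mathsf X$. Let $g=\min\{p_{\mathsf A}+p_{\mathsf B},\,p_{\mathsf C}\}$.

**Step 1: a bound that is linear in the items.** We show that $i$'s expected value is at least
$$\sum_j\mathbb E[w_j]\,\big((1-\theta)I_j+\theta(g_j-\tfrac32\eta)\big).\tag{4}$$

In Mode I, if $i$ arrives at time $t\le1-\eta$, item $j$ is available with probability $\prod_{k\ne i}(1-tu_k)$. For every $t\in[0,1]$ this product is at most $P+1-t$. So the event that Mode I is used and $i$ is not late contributes at least
$$(1-\theta)\sum_j\mathbb E[w_j]\,(I_j-\eta P_j-\eta^2/2).\tag{5}$$

The two remaining events, Mode II and Mode I with $i$ late, each have probability $\theta$. We couple them. Let $T$ be $i$'s bundle in Mode II. Now swap the pairs of all $k\succ i$ once more, and run Mode I with fresh times conditioned on $i$ being late. Let $Z$ be her bundle in this run. The extra swaps preserve the joint law of the pairs, so $Z$ has the correct distribution.

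In the second run, $J_i$ is exactly the set of items in no other bidder's first set. Let $G$ be the union of the second sets of the late bidders who precede $i$ in that run. The sets $J_i$ and $G$ are independent of $i$'s data, and
$$Z\supseteq(S\cup S')\cap(J_i\setminus G),\qquad\Pr[j\in J_i]=P_j,\qquad\Pr[j\in G]\le\eta/2.$$
Submodularity gives
$$v(T)+v(Z)\ge v(T\cup Z)+v(T\cap Z)\ge w(T\cup Z)+w'(T\cap Z).$$

Condition on $i$'s data. The following probabilities depend only on her letter at $j$.

- For $\mathsf A$: $j\in T$ implies $j\notin J_i$, so $\Pr[j\in T\cup Z]\ge p_{\mathsf A}+P-\eta/2$.
- For $\mathsf B$: $j\in T$ implies $j\in J_i$, so $\Pr[j\in T\cap Z]\ge p_{\mathsf B}-\eta/2$.
- For $\mathsf C$: $\Pr[j\in T\cup Z]+\Pr[j\in T\cap Z]=p_{\mathsf C}+\Pr[j\in Z]\ge p_{\mathsf C}+P-\eta/2$.

Exchangeability gives $\mathbb E[w_j\mathbf 1_{\mathsf A}]=\mathbb E[w'_j\mathbf 1_{\mathsf B}]$ and $\mathbb E[w_j\mathbf 1_{\mathsf C}]=\mathbb E[w'_j\mathbf 1_{\mathsf C}]$. Hence
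$$\mathbb E[v(T)+v(Z)]\ge\sum_j\mathbb E[w_j]\,(g_j+P_j-\eta).$$
Multiply by $\theta$ and add (5). The terms $P_j$ cancel, which proves (4).

**Step 2: bounding $I$.** We show that
$$e^{-0.4q_i}I\ge\rho_0+0.011q_i+0.26(1-L)+0.025Y.\tag{6}$$

Let $t$ have density $e^{-t}/\rho_0$ on $[0,1]$, and let $\mu_\ell=\mathbb Et^\ell$. For $\ell=1,2,3,4$, the numbers $\rho_0\mu_\ell$ are $1-2/e$, $2-5/e$, $6-16/e$ and $24-65/e$. Thus
$$\mu_1>0.418,\quad\mu_2<0.2541,\quad\mu_3<0.181,\quad\mu_4<0.139.$$

Let $q\in[0,1]$ and $y=qe^{-0.4q}$, so that $y<0.671$. Starting from $q\ge y$ and substituting three times into $q\ge y(1+0.4q+0.08q^2)$ gives
$$q\ge y+0.4y^2+0.24y^3+0.16y^4.$$
Since the moments decrease and $\mu_4/(4(1-y))<0.106$,
$$-\mathbb E\ln(1-ty)=\sum_{\ell\ge1}\frac{\mu_\ell y^\ell}{\ell}\le\mu_1y+\frac{\mu_2y^2}2+\frac{\mu_3y^3}3+0.106y^4.$$
Therefore
$$\mu_1q+\mathbb E\ln(1-ty)\ge0.04y^2+0.039y^3-0.04y^4\ge0.04y^2.$$
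By (3) and Jensen's inequality,
$$I\ge\rho_0\,\mathbb E\Big[e^t\prod_{k\ne i}(1-ty_k)\Big]\ge\rho_0\exp\big(\mu_1(1-L+q_i)+0.04Y\big).$$
Multiplying by $e^{-0.4q_i}$ and using $e^x\ge1+x$ gives (6).

**Step 3: bounding $g$.** We show that
$$g\ge0.66-3Y-2(1-L).\tag{7}$$

Condition on the numbers $N$ of other flexible bidders and $K$ of other $\mathsf C$-bidders at $j$. The letters of the flexible bidders are independent fair coins. If anyone has letter $\mathsf C$, the eligible bidders are exactly the $\mathsf A$-bidders. So the conditional value of $p_{\mathsf C}$ is
$$g_{\mathsf C}(N,K)=\frac{3+2\cdot2^{-N}}{5(K+1)},$$
and for $K\ge1$ the conditional value of $p_{\mathsf A}+p_{\mathsf B}$ is
$$g_{\mathsf F}(N,K)=\frac25\,\mathbb E\frac1{1+\mathrm{Bin}(N,1/2)}=\frac25\cdot\frac{2-2^{-N}}{N+1}.$$

If nobody has letter $\mathsf C$, read the letters in the order $\prec$. We claim that a nonempty word has an eligible bidder unless it is the single letter $\mathsf A$. Indeed, an $\mathsf A$ is ineligible only if all earlier letters are $\mathsf B$ and all later letters are $\mathsf A$. So if no $\mathsf A$ is eligible, the word is $\mathsf B\cdots\mathsf B$ or $\mathsf B\cdots\mathsf B\mathsf A$. Its last $\mathsf B$, if there is one, is then eligible.

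By symmetry, a flexible bidder $i$ therefore wins with probability $1/(N+1)$ if $N\ge1$, and with probability $1/2$ if $N=0$. Thus
$$g_{\mathsf F}(N,0)=\min\{1,\,2/(N+1)\}.$$
Both $g_{\mathsf C}$ and $g_{\mathsf F}$ take values in $[0,1]$ and are nonincreasing in each argument.

Next we compare $(N,K)$ with Poisson variables. By (2) and (3), $\sum_{k\ne i}c_k\le\frac12+Y+2(1-L)$. Independently erase $\mathsf C$ letters, with total probability at most $Y+2(1-L)$, so that their remaining probabilities $c'_k$ sum to some $r\le1/2$.

Bidder $k$ now has a letter with probability $\ell_k=2(u_k-c_k)+c_k'\le2y_k$. Couple it with the first of $\mathrm{Poi}(\ell_k)$ independent letters having the same conditional law. This coupling fails with probability $\ell_k-(1-e^{-\ell_k})\le2y_k^2$. Also, $\sum_{k\ne i}(u_k-c_k)\le s:=1-r$.

So, outside an event of probability at most $3Y+2(1-L)$, the pair $(N,K)$ is dominated by independent variables $(\mathrm{Poi}(2s),\mathrm{Poi}(r))$. For these variables, the expectations of $g_{\mathsf C}$ and $g_{\mathsf F}$ are
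$$\bar g_{\mathsf C}=\frac{3+2e^{-s}}5\int_0^1e^{-rt}dt,\qquad
\bar g_{\mathsf F}=\frac{e^{-r}\big(1-(1+s)e^{-2s}\big)+\frac25(1-e^{-r})(1-e^{-s})}{s}.$$
At $r=s=1/2$ they equal $0.6630\ldots$ and $0.6675\ldots$ On the range $r\in[0,1/2]$, with $s=1-r$, we have $\frac d{dr}\ln\bar g_{\mathsf C}\le\frac25-\mu_1<0$. By the AM–GM inequality,
$$\frac d{ds}(s\bar g_{\mathsf F})=0.6e^{s-1}+0.4e^{-s}+se^{-1-s}\ge2\sqrt{0.24/e}+\tfrac12e^{-3/2}>0.7.$$
Hence both expectations exceed $0.66$ on the whole range, which proves (7).

**Step 4: combining the bounds.** Since $0.66-\frac32\eta>0.647$, inequality (7) gives
$$e^{-0.4q_i}(g-\tfrac32\eta)\ge0.647-0.26q_i-3Y-2(1-L).$$
Add $\theta=0.008$ times this to $1-\theta=0.992$ times (6). The resulting coefficients of $q_i$, $Y$ and $1-L$ are all nonnegative. The constant term is $\rho_0+0.008(0.647-\rho_0)>\rho_1$.

Finally, $\mathbb Ew_j=\tau e^{-0.4q_{ij}}\mathbb Ew_j(R)$ and $\sum_j\mathbb Ew_j(R)=v(D)$. So (4) is at least $\tau\rho_1v(D)$. ∎

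## 4. The auction

The auction has a rarely used *trial market*, which solves the relaxation at uniform prices, and a *main market*, which rounds the solution. All bids are submitted at once.

**Price function.** Let $\beta\le1/10$ be a sufficiently small constant multiple of $\varepsilon/(n^2m)$. Set
$$H=4n/\beta,\qquad\kappa=H/\beta,\qquad\varphi(t)=\min\{H,\,(1+t)_+^{\kappa}\}.$$
The argument $t$ will be an excess demand. The function $\varphi$ is $\kappa H$-Lipschitz and satisfies
$$\varphi(t)=H\ \text{ for }t\ge\beta,\qquad\quad-t\,\varphi(t)\le\beta\ \text{ for all }t.\tag{8}$$
The first property follows from Bernoulli's inequality. The second, an approximate form of complementary slackness, follows from $x(1-x)^\kappa\le1/\kappa$ on $[0,1]$.

**Bids.** Let $\gamma$ be the reciprocal of a large integer, fixed in Lemma 6. A *grid lottery* has at most $m+1$ nonempty bundles, with probabilities that are multiples of $\gamma$.

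Each bidder $i$ submits a grid lottery $D_i$ and a pair $(S_i,S_i')$. These determine a vector $\zeta\in[0,1]^d$, where $d=4nm$. Its $i$th *block* is
$$\Big(x_j(D_i),\ \ x_j(D_i)^2,\ \ \tfrac12\big(\mathbf 1[j\in S_i]+\mathbf 1[j\in S'_i]\big),\ \ \mathbf 1[j\in S_i\cap S'_i]\Big)_{j\in M}.$$
Bidders 1 and 2 also submit *forecasts* $f^1,f^2\in[0,1]^d$, with entries that are multiples of $\gamma$.

**Prices.** Given $z=(q_{ij},Q_{ij},u_{ij},c_{ij})_{i,j}\in[0,1]^d$, define
$$\sigma_{ij}=(Q_{ij}-q_{ij}^2)_+,\qquad L_j=\sum_iq_{ij},\qquad U_j=\sum_i(\sigma_{ij}+2q_{ij}).$$
The uniform prices are $p_j=\varphi(L_j-1)=\min\{H,L_j^\kappa\}$ and $\pi_j=\varphi(U_j-\frac52)$. Bidder $i$'s *trial cost* for a lottery with marginals $x$ is
$$\sum_j\Big(p_jx_j+\pi_j\big(x_j^2+2(1-q_{ij})x_j\big)\Big).$$
It is nonnegative and nondecreasing in $x$.

Define the *quotas*
$$y_{ij}=(1-\beta)q_{ij}\,e^{-0.4(1-\beta)q_{ij}},\qquad\bar c_{ij}=y_{ij}^2+(1-\beta)\sigma_{ij}.$$
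Bidder $i$'s *main cost* for a pair $(S,S')$ is
$$\sum_j\Big(\varphi(u_{ij}-y_{ij})\,\frac{\mathbf 1[j\in S]+\mathbf 1[j\in S']}2+\varphi(c_{ij}-\bar c_{ij})\,\mathbf 1[j\in S\cap S']\Big).$$
Bidder 1's costs are computed with $z=f^2$. Everyone else's are computed with $z=f^1$.

**Outcome.**

- With probability $\beta$, one uniformly random bidder $i$ receives a sample from $D_i$ and pays her trial cost.
- Otherwise, the pair rule allocates the items and every bidder pays her main cost.

In both cases, bidder $a\in\{1,2\}$ receives the bonus $\beta(1-\|f^a-\Theta^a\|_2^2/d)$. Here $\Theta^a$ is $\zeta$ with block $a$ replaced by block $a$ of the other forecast $f^{3-a}$.

## 5. Proof of Theorem 1

Fix a $\delta$-equilibrium. From now on let $z=\mathbb E\zeta$, and call the costs computed at this $z$ *ideal*. In particular, $\sigma_{ij}=\operatorname{Var}x_j(D_i)$. Put $h=\beta/H$ and $V_i=\mathbb E\,v_i(D_i)$.

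**Lemma 6 (price taking).** One can choose $\delta,\gamma=(\beta/nm)^{O(1)}$ so that, at ideal costs, the following hold for every bidder.

(a) No alternative rule for choosing her lottery, even among non-grid lotteries, raises her expected lottery value minus trial cost by more than $h^2$.

(b) No alternative rule for choosing her pair raises her expected main-market value minus main cost by more than $h^2$.

*Proof.* Bidder $a$'s forecast affects her utility only through her bonus. The target $\Theta^a$ is independent of her valuation and bid. So $\mathbb E\|f^a-\Theta^a\|^2$ equals $\mathbb E\|f^a-\mathbb E\Theta^a\|^2$ plus a term she does not control. Comparing with the grid point nearest to $\mathbb E\Theta^a$ gives
$$\mathbb E\|f^a-\mathbb E\Theta^a\|^2\le\omega^2:=d\delta/\beta+d\gamma^2.$$

Outside block $a$, the vector $\mathbb E\Theta^a$ agrees with $z$. On block $a$ it agrees with $\mathbb Ef^{3-a}$. By the same bound for the other forecaster, this is within $\omega$ of $z$ on that block. Hence $\mathbb E\|f^a-z\|\le2\omega$.

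Uniformly over bids, all costs are $\Lambda$-Lipschitz in $z$ for some $\Lambda=\mathrm{poly}(n,m,1/\beta)$. So passing to ideal costs changes the expected cost of any strategy by at most $2\Lambda\omega$.

Given $v$, any lottery can be replaced by a grid lottery with no larger marginals, losing at most $(m+1)\gamma$ in value. To see this, maximize value subject to the given marginals. A basic optimal solution has at most $m+1$ bundles. Round their probabilities down and move the remainder to $\emptyset$.

A bidder's lottery affects her utility only through the trial market, where she is served with probability $\beta/n$. Her pair affects her utility only through the main market. So the gains in (a) and (b) are at most $n\delta/\beta+4\Lambda\omega+(m+1)\gamma$. This is at most $h^2$ for polynomially small $\delta$ and $\gamma$. ∎

With this $\gamma$, bids have $O(m^2+nm\log(nm/\varepsilon))$ bits. All costs below are ideal. Since empty requests cost nothing, Lemma 6 shows that each bidder's expected trial cost and expected main cost are each at most 2.

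**Step 1: the trial lotteries are nearly feasible.** The total expected trial cost is
$$\sum_j\Big(p_jL_j+\pi_j\sum_i(\sigma_{ij}+2q_{ij}-q_{ij}^2)\Big)\ge\sum_j\big(p_jL_j+\pi_jU_j/2\big).$$
It is at most $2n<H$. By (8), $L_j\le1+\beta$ and $U_j\le\frac52+\beta$. Therefore the numbers $(1-\beta)q_{ij}$ and $(1-\beta)\sigma_{ij}$ satisfy (2).

**Step 2: the trial lotteries are nearly optimal.** Fix an optimal allocation rule that allocates every item. Let $D_i^*$ be the law of $i$'s bundle given $v_i$. Write $x^*_{ij}=x_j(D_i^*)$, $x_{ij}=x_j(D_i)$ and $\Delta_{ij}=x^*_{ij}-x_{ij}$. Then $\sum_i\mathbb Ex_{ij}^*\le1$, and Lemma 4 gives $\sum_i\operatorname{Var}x^*_{ij}\le\frac12$.

Let bidder $i$ deviate to $(1-h)D_i+hD_i^*$. Her trial cost for item $j$ rises by
$$h\,p_j\Delta_{ij}+h\,\pi_j\big(2(x_{ij}-q_{ij})\Delta_{ij}+2\Delta_{ij}\big)+h^2\pi_j\Delta_{ij}^2.$$
Moreover,
$$2\,\mathbb E[(x_{ij}-q_{ij})\Delta_{ij}]=2\operatorname{Cov}(x_{ij},x^*_{ij})-2\sigma_{ij}\le\operatorname{Var}x^*_{ij}-\sigma_{ij}.$$
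Apply Lemma 6(a), divide by $h$, and sum over $i$. Using (8),
$$\mathrm{OPT}-\sum_iV_i\le\sum_j\Big(p_j(1-L_j)+\pi_j(\tfrac52-U_j)\Big)+nmhH+nh\le O(nm\beta).\tag{9}$$

**Step 3: the pairs nearly respect the quotas.** If $u_{kj}\ge y_{kj}+\beta$ or $c_{kj}\ge\bar c_{kj}+\beta$, then (8) makes bidder $k$'s expected main cost at least $H\beta>2$. So neither happens.

We can therefore make her pair meet both quotas at $j$ by deleting $j$ from both sets on an event of probability at most $3\beta$. Probability $\beta$ suffices to correct $c_{kj}$, and a further $2\beta$ suffices to correct $u_{kj}$.

Do this for all $j$, independently across bidders. The modified pairs satisfy (3) for the scaled numbers of Step 1. They differ from the equilibrium pairs with probability at most $3nm\beta$.

**Step 4: the main market delivers the value.** Let bidder $i$ draw her equilibrium lottery $D_i$ and then form her pair as in Lemma 5, using the scaled numbers and $\tau=1-\beta$. Apply that lemma conditionally on $(v_i,D_i)$. By Step 3, her expected main-market value is at least
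$$(1-\beta)\rho_1V_i-3nm\beta.$$

She keeps item $j$ with probability $\tau_j=(1-\beta)e^{-0.4(1-\beta)q_{ij}}$. So the usage of her new pair is
$$\tau_jq_{ij}=y_{ij}\qquad\text{and}\qquad\tau_j^2Q_{ij}=y_{ij}^2+\tau_j^2\sigma_{ij}\le\bar c_{ij}.$$
By (8), her expected main cost rises by at most
$$\sum_j\Big(\varphi(u_{ij}-y_{ij})(y_{ij}-u_{ij})+\varphi(c_{ij}-\bar c_{ij})(\bar c_{ij}-c_{ij})\Big)\le2m\beta.$$

By Lemma 6(b), her equilibrium value in the main market is thus at least $\rho_1V_i-O(nm\beta)$. Sum over $i$, use (9), and multiply by the probability $1-\beta$ of the main market. The expected welfare is at least
$$\rho_1\mathrm{OPT}-O(n^2m\beta)\ge\rho_1\mathrm{OPT}-\varepsilon.\qquad∎$$

## 6. Proof of Theorem 2

We change only the main market. In place of a pair, bidder $i$ submits a second grid lottery $\tilde D_i$, and the pair coordinates of $\zeta$ are set to zero. If the profile $(\tilde D_i)$ is feasible, the main market applies the oblivious rounding to it. Otherwise it allocates nothing. The main cost is
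$$\frac n{\beta^2}\sum_j\big(x_j(\tilde D_i)-(1-2\beta)q_{ij}\big)_+.$$

Lemma 6, with second lotteries in place of pairs, and Step 1 of §5 hold as before. In Step 2, take $(D_i^*)$ to be an optimal LP solution. Its marginals are constants, so they have variance zero. This gives
$$L_j\le1+\beta,\qquad\sum_iV_i\ge\mathrm{LP}-O(nm\beta).$$
None of these arguments uses submodularity.

Each bidder's expected main cost is at most 2. By Markov's inequality, with probability at least $1-2\beta$, bidder $k$ satisfies
$$x_j(\tilde D_k)\le(1-2\beta)q_{kj}+\beta/n\quad\text{for all }j.$$
If all bidders satisfy this, the profile is feasible, because $(1-2\beta)(1+\beta)+\beta\le1$.

Since $v_i$ is fixed, the average of $i$'s equilibrium trial lotteries has marginals $q_{ij}$ and value $V_i$. Scale this lottery by $1-2\beta$, put the remaining mass on $\emptyset$, and convert it to a grid lottery as in Lemma 6.

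Submitting the result as $\tilde D_i$ has ideal cost zero. It makes the profile feasible with probability at least $1-2n\beta$, so it yields expected value at least $\rho V_i-O(nm\beta)$. Costs are nonnegative, so Lemma 6(b) gives the same bound on $i$'s equilibrium value in the main market. Summing over $i$ proves the theorem. ∎

**Corollary 7.** Let a valuation class be closed under nonnegative linear combinations, and suppose $\mathrm{OPT}\ge\rho\,\mathrm{LP}$ on all its instances. Then the conclusion of Theorem 2 holds with this $\rho$.

*Proof.* We use the minimax argument of [FFT]. Fix a feasible profile $(D_i)$. One player chooses a random allocation $(T_i)$. The other chooses valuations from the class with $\sum_i v_i(M)\le1$, which form a convex set. The payoff $\sum_i(\mathbb Ev_i(T_i)-\rho v_i(D_i))$ is bilinear.

By hypothesis and the minimax theorem, one random allocation makes the payoff nonnegative for all valuations. Setting all but one valuation to zero shows that it is an oblivious $\rho$-rounding. ∎

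Thus simple auctions attain the submodular integrality gap, whatever its exact value is.

## 7. Proof of Theorem 3

Let $(D_i)$ be feasible and write $x_{ij}=x_j(D_i)$. The rounding samples one bundle per bidder and gives each request at most half of the item. It then distributes the remainder according to the marginals.

**The rounding.** Sample $S_i\sim D_i$ independently, and let $\mathbf S=(S_i)_i$. Define auxiliary counts $N_{ij}$, independent given $\mathbf S$, as follows.

- If $j\notin S_i$, then $N_{ij}=0$.
- If $j\in S_i$, then $N_{ij}=k$ with probability $e^{-x_{ij}}x_{ij}^{k-1}/k!$ for each $k\ge1$, and $N_{ij}=0$ with the remaining probability.

Then $N_{ij}\sim\mathrm{Poi}(x_{ij})$ and $\mathbb E[N_{ij}\mid\mathbf S]=\mathbf 1[j\in S_i]$. Add an independent $N_{0j}\sim\mathrm{Poi}(1-\sum_ix_{ij})$, so that $N_j=\sum_{i\ge0}N_{ij}\sim\mathrm{Poi}(1)$. Put
$$a_{ij}=\mathbb E\Big[\frac{N_{ij}}{\max\{2,N_j\}}\,\Big|\,\mathbf S\Big],\qquad b_j=\mathbb E\big[(1-N_j/2)_+\mid\mathbf S\big].$$
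These satisfy $a_{ij}\le\frac12\mathbf 1[j\in S_i]$ and $\sum_ia_{ij}+b_j\le1$.

Given $\mathbf S$, and independently across items, assign $j$ to $i$ with probability $1-(1-a_{ij})e^{-b_jx_{ij}}$. This is at most $a_{ij}+b_jx_{ij}$, so the probabilities sum to at most 1.

**Analysis.** Fix $i$ and a submodular $v$, and let $\bar w_j=\mathbb E\,w_j(S_i)$. Condition on $\mathbf S$. Bidder $i$'s bundle is distributed as $A\cup B$. Here $A$ contains $j$ with probability $a_{ij}$, and $B$ contains $j$ with probability $1-e^{-b_jx_{ij}}$, all independently.

*The set $B$.* We adapt the Poisson-clock argument of [CCPV]. Let item $j$ become active at time $1-b_j$ and then arrive at rate $x_{ij}$. Let $M_t$ be the set of active items and $B_t$ the set of items that have arrived by time $t$. Then $B_1$ has the law of $B$.

Put $F(t)=\mathbb E\,v(B_t)$ and draw a fresh $R\sim D_i$. For all but finitely many $t$, submodularity and (1) give
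$$F'(t)=\sum_{j\in M_t}x_{ij}\,\mathbb E[v(B_t\cup\{j\})-v(B_t)]\ge\mathbb E\,v\big(B_t\cup(R\cap M_t)\big)-F(t)\ge\sum_{j\in M_t}\bar w_j-F(t).$$
Multiplying by $e^{t-1}$ and integrating over $[0,1]$ yields
$$\mathbb E[v(B)\mid\mathbf S]\ge\sum_j\bar w_j(1-e^{-b_j}).\tag{10}$$

*Adding $A$.* Condition also on $B$. For $j\in S_i$, let $d_j$ be the marginal value of $j$ given $B\cup(S_i)_{<j}$. Then
$$0\le d_j\le w_j(S_i),\qquad\sum_{j\in S_i}\big(w_j(S_i)-d_j\big)=v(S_i)-v(B\cup S_i)+v(B)\le v(B).$$
Since $A\subseteq S_i$ and $a_{ij}\le\frac12$,
$$\mathbb E[v(A\cup B)\mid\mathbf S,B]\ge v(B)+\sum_{j\in S_i}a_{ij}d_j\ge\tfrac12v(B)+\sum_ja_{ij}w_j(S_i).\tag{11}$$

*Averaging over $\mathbf S$.* We have $\mathbb E[N_{ij}\mid N_j]=x_{ij}N_j$. So for $x_{ij}>0$,
$$\mathbb E[a_{ij}\mid j\in S_i]=\frac{\mathbb Ea_{ij}}{x_{ij}}=\mathbb E\min\{1,N_j/2\}=1-\frac3{2e}.$$
The number $a_{ij}$ depends on $S_i$ only through $\mathbf 1[j\in S_i]$. Hence $\mathbb E[a_{ij}w_j(S_i)]=(1-\frac3{2e})\bar w_j$. By Jensen's inequality,
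$$\mathbb E[1-e^{-b_j}]\ge\mathbb E\big[1-e^{-(1-N_j/2)_+}\big]=\frac{2-e^{-1}-e^{-1/2}}e.$$
Combining these with (10) and (11),
$$\mathbb E\,v(A\cup B)\ge\Big(1-\frac3{2e}+\frac{2-e^{-1}-e^{-1/2}}{2e}\Big)\sum_j\bar w_j=\rho_2\,v(D_i).\qquad∎$$

The numbers $a_{ij}$ and $b_j$ can be computed to inverse-polynomial accuracy by truncated convolution. The configuration LP is solvable in polynomial time with demand queries (see [FV]). So Theorem 3 gives a polynomial-time $0.6368$-approximation in that model.

## 8. Limitations

The auctions are simple in the formal sense of Roughgarden's question, but they are not proposed as practical formats. The proofs use the independence of bidders' strategies. Unlike [ST], they therefore do not cover coarse correlated equilibria. The optimal constant, which is at most $1-1/(2e)$, remains open.
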